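\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\title{Borsuk--Ulam theorems for Stiefel manifolds and mass partitions with optimal logarithmic error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge2$. We prove that an equivariant map from the Stiefel manifold $V_{d,k}$ to a sum of the standard representations $W_j^+$ of the hyperoctahedral group has a zero once the dimension of the source exceeds that of the target by $C_k\log d$. The order of this term is optimal.

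Let $\Delta^*(m,k,n)$ be the least dimension in which any $m$ measures admit $k$ orthogonal hyperplanes, every $n$ of which cut each measure into $2^n$ equal parts. For $2\le n\le k$ we show that
\[
\Delta^*(m,k,n)=\frac mk\sum_{j=1}^n\binom kj+O_k(\log m),
\]
and that the error has order exactly $\log m$ for almost all $m$. Both statements also hold without orthogonality. Thus, for every $k\ge2$, the formula conjectured by Ramos is asymptotically correct, although it is false for almost all $m$. We also prove that for large $m$ the orthogonal partition problem is equivalent to its Borsuk--Ulam problem.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Musin~\cite{Mus} proved that certain equivariant maps on Stiefel manifolds have a zero whenever an explicit polynomial survives modulo~$2$, and deduced bounds for orthogonal mass partitions. Parity criteria of this kind can miss the dimension count by a constant factor. We remove the polynomial hypothesis at the cost of a logarithmic term, and we show that this cost cannot be avoided.

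Section~2 proves the zero theorems, using complex cobordism and a $2$-adic estimate for products of linear forms. Section~3 turns maps without zeros into measures without equipartitions. Section~4 constructs such maps and proves the bounds for partitions.

Throughout, $k\ge2$ is fixed, logarithms are binary, and maps are continuous. The constants $c,C>0$ and all implied constants depend only on $k$ and may change from line to line. Unless stated otherwise, $I$ and $T$ are nonempty subsets of $[k]=\{1,\dots,k\}$.

\subsection{Borsuk--Ulam theorem for Stiefel manifolds}

Let $A_k=(\Z/2)^k$ and $B_k=A_k\rtimes S_k$. Write $\R_I$ for the line on which the $i$th generator of $A_k$ acts by $-1$ exactly when $i\in I$. Permuting summands makes $W_j^+=\bigoplus_{|I|=j}\R_I$ a representation of $B_k$. The group $B_k$ acts freely, by signed permutations, on the manifold $V_{d,k}$ of orthonormal $k$-frames in $\R^d$.

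If $\dim U>\dim V_{d,k}$, a generic equivariant map $V_{d,k}\to U$ has no zero. In the other direction, \cite[Theorem~1.1]{Mus} gives a zero under a nonvanishing hypothesis on the mod~$2$ Euler polynomial of $U$. Our main theorem needs only a comparison of dimensions.

\begin{thm}\label{thm:stiefel}
Let $d\ge k$ and $U=\bigoplus_{j=1}^k(W_j^+)^{\oplus c_j}$ with $c_j\ge0$. If
\[
\dim U\le\dim V_{d,k}-C\log d,
\]
then every $A_k$-equivariant map $V_{d,k}\to U$ has a zero. The term $C\log d$ cannot be replaced by $o(\log d)$, even for $B_k$-equivariant maps.
\end{thm}

The first assertion follows from a theorem on products of spheres.

\begin{thm}\label{thm:spheres}
Let $U=\bigoplus_I\R_I^{\oplus m_I}$. Suppose that
\[
\sum_{i\in T}n_i\ \ge\ \sum_{I\subseteq T}m_I+C\log(2+\dim U)\qquad\text{for every }T.
\]
Then every $A_k$-equivariant map $S^{n_1}\times\dots\times S^{n_k}\to U$ has a zero.
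\end{thm}

Without the logarithm these inequalities are necessary, by general position on $\prod_{i\in T}S^{n_i}$. For $k=2$, the theorem is close to Davis's nonimmersion theorem for real projective spaces~\cite{Dav}. The idea of using cobordism Euler classes on products of projective spaces comes from that work and from Astey~\cite{Ast}.

\subsection{Hyperplane mass partitions}

A \emph{measure} is a finite nonzero Borel measure that vanishes on affine hyperplanes. The Gr\"unbaum--Hadwiger--Ramos problem asks for the least dimension $\Delta(m,k)$ in which any $m$ measures can be cut into $2^k$ equal parts by the same $k$ hyperplanes. The general bounds
\[
\left\lceil\frac{2^k-1}{k}\,m\right\rceil\le\Delta(m,k)\le m+(2^{k-1}-1)2^{\lfloor\log m\rfloor}
\]
are due to Ramos~\cite{Ram} and to Mani-Levitska, Vre\'cica and \v Zivaljevi\'c~\cite{MVZ}, respectively. For large $k$ they differ by a factor of order $k$.

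Ramos conjectured that the lower bound is exact. This is true for $k=2$ when $m$ is within one of a power of two~\cite{BFHZ}. Sober\'on~\cite{Sob} disproved the conjecture by showing $\Delta(1,4)=5$. Frick~\cite{Fri} then showed $\Delta(m,2)\ge3m/2+1$ for $m\equiv2\pmod4$, $m\ge6$. Each of these results raises the lower bound by one.

\begin{thm}\label{thm:ramos}
For all $m\ge2$ we have $\Delta(m,k)\le\frac{2^k-1}{k}m+C\log m$. For a set of $m$ of natural density one, $\Delta(m,k)\ge\frac{2^k-1}{k}m+c\log m$.
\end{thm}

\subsection{Orthogonal mass partitions}

Let $2\le n\le k$. Denote by $\Delta(m,k,n)$ the least dimension in which any $m$ measures admit $k$ hyperplanes such that any $n$ of them equipartition each measure~\cite{BK}. Requiring the hyperplanes to be mutually orthogonal defines $\Delta^*(m,k,n)$. Put
\[
\alpha_n(t)=\sum_{j=1}^n\binom tj,\qquad \alpha=\alpha_n(k),\qquad \beta=\sum_{j=0}^{n-1}\binom{k-1}{j}.
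\]
By \cite[Theorem~1.5]{Mus},
\begin{equation}\label{eq:oldlower}
\Delta^*(m,k,n)\ge\frac{\alpha m}{k}+\frac{k-1}2 .
\end{equation}
The same theorem, relying partly on~\cite{MSZ}, gives the upper bound $m+(\beta-1)2^{\lfloor\log m\rfloor}$ when $n=2$, $n=k$, or $m$ is a power of two. It leaves the other cases open. For $(k,n)=(4,3)$, Fakhrutdinov, Khamatov and Musin~\cite{FKM} found the exact reach of the polynomial criterion. At powers of two it gives $5m$, whereas $\alpha m/k=7m/2$.

Call a binary digit $1$ of $m$ \emph{isolated} if its distance from every other digit $1$ is at least $k+2$. Let $\iota(m)$ be the number of isolated digits.

\begin{thm}\label{thm:mass}
For $2\le n\le k$ and $m\ge2$,
\[
\frac{\alpha m}{k}+c\,\iota(m)-C\le\Delta(m,k,n)\le\Delta^*(m,k,n)\le\frac{\alpha m}{k}+C\log m .
\]
\end{thm}

The law of large numbers, applied to disjoint blocks of $2k+3$ digits, gives $\iota(m)\ge c\log m$ on a set of density one. So the error has order exactly $\log m$ for almost all $m$, and the case $n=k$ is Theorem~\ref{thm:ramos}. For $n\ge3$ we have $\alpha/k<(\beta+1)/2$. Hence the upper bound left open in~\cite{Mus} holds for all large $m$, with a margin linear in $m$.

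The lower bound rests on a converse to the usual test map argument. Set
\[
W=W_1^+\oplus\dots\oplus W_n^+,\qquad
U_m=(W_1^+)^{\oplus(m-1)}\oplus\bigoplus_{j=2}^n(W_j^+)^{\oplus m}.
\]

\begin{thm}\label{thm:equiv}
For $2\le n\le k$ and $m\ge C$, the number $\Delta^*(m,k,n)$ equals the least $d\ge k$ for which every $B_k$-equivariant map $V_{d,k}\to U_m$ has a zero.
\end{thm}

We do not compute the constants or obtain new exact values. For small $m$ our estimates do not replace the earlier ones.

\section{The zero theorem}

Write $\Z[x]=\Z[x_1,\dots,x_k]$, $\ell_I=\sum_{i\in I}x_i$ and $h=\prod_I\ell_I$.

\subsection{Coefficients of products of linear forms}

\begin{thm}\label{thm:coeff}
Let $g=\prod_I\ell_I^{m_I}$ with $m_I\ge0$, and suppose that
\begin{equation}\label{eq:hall}
\sum_{i\in T}d_i>\sum_{I\subseteq T}(m_I+k-1)\qquad\text{for every }T.
\end{equation}
If $K\ge1$ and $g\in(2^K,x_1^{d_1},\dots,x_k^{d_k})$, then $K\le C\log(2+\deg g)$.
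\end{thm}

The proof uses differential forms modulo $2^K$. For $k=2$ it is a version of the Wronskian proof of the Mason--Stothers theorem. Lemma~\ref{lem:derham} is a quantitative form of Brieskorn's lemma~\cite{Bri}, and the role of Frobenius is modelled on Coleman integration~\cite{Col}.

Let $\Lambda=\Z/2^K$ and $\cO=\Lambda[x][1/h]$. We write forms over $\cO$ in the basis of wedge products of the $\dd x_i/x_i$. A form has \emph{size} at most $s$ if its coefficients are $\Lambda$-linear combinations of products of at most $s$ of the elements $x_i$, $\ell_I^{-1}$. A fixed integer polynomial that is congruent modulo $2$ to a product of $\ell_I$'s is a unit of $\cO$. By the geometric series, its inverse has size $O(K)$.

Put $M=\max(K,2+\deg g)$, and call a form \emph{tame} if its size is $M^{O(1)}$. The differential $\dd$ preserves tameness, and so do the following operators. Each will be applied a bounded number of times.
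\begin{itemize}
\item The pullback $\phi$ under $x_i\mapsto x_i^2$. It commutes with $\dd$ and multiplies sizes by $O(K)$.
\item The constant term $\ct_T$: in each coefficient replace $x_i$ by $tx_i$ for $i\in T$, expand in $\cO((t))$, and take the coefficient of $t^0$. This at most triples sizes, fixes constants, and commutes with $\dd$ and $\phi$.
\end{itemize}
If $T\subset T'$, then $\ct_T$ and $\ct_{T'}$ commute. Indeed, after both substitutions each $\ell_I$ is a monomial in $t,t'$ times a unit of $\cO[[t,t']]$, and both composites extract the constant term of this double expansion.

\begin{lemma}\label{lem:derham}
Let $\omega$ be a closed tame $q$-form. There is $N=O(\log M)$ such that $2^N\omega\in\Lambda$ if $q=0$, and $2^N(\phi-2^q)\omega=\dd\eta$ with $\eta$ tame if $q>0$.
\end{lemma}

\begin{proof}
We first show, by induction on the number of variables, that
\begin{equation}\label{eq:brieskorn}
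2^N\omega=\lambda+\dd\eta ,
\end{equation}
where $\eta$ is tame and $\lambda$ is a $\Lambda$-linear combination of $q$-fold products of the forms $\dd\ell_I/\ell_I$. With no variables there is nothing to prove.

Let $\cO'$ and $\Omega'$ be the ring and the de Rham complex in the first $k-1$ variables. For $J\subseteq[k-1]$, possibly empty, put $y_J=\ell_{J\cup\{k\}}$. The differences $y_J-y_{J'}$ with $J\ne J'$ are units of $\cO'$. By partial fractions, $\cO$ is free over $\cO'$ on the elements $x_k^a$ $(a\ge0)$ and $y_J^a$ $(a<0)$. The expansion is obtained from
\[
\frac{x_k}{y_J}=1-\frac{y_J-x_k}{y_J},\qquad
\frac1{y_Jy_{J'}}=\frac1{y_{J'}-y_J}\Bigl(\frac1{y_J}-\frac1{y_{J'}}\Bigr).
\]
Each use of these identities lowers the number of factors involving $x_k$. So an element of size $s$ has exponents $|a|\le s$ and coefficients of size $O(Ks)$.

It follows that the de Rham complex of $\cO$ is the direct sum of the subcomplexes
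\[
\Omega',\qquad \frac{\dd y_J}{y_J}\wedge\Omega',\qquad
y_J^a\,\Omega'\oplus y_J^a\frac{\dd y_J}{y_J}\wedge\Omega' ,
\]
where in the last family either $a<0$, or $a>0$ and $J=\varnothing$. The components of $\omega$ are closed and tame. The induction hypothesis handles those of the first two types. If $\omega'=y^a\xi+y^{a-1}\dd y\wedge\zeta$ is closed, then $\dd\zeta=a\xi$, and so $a\omega'=\dd(y^a\zeta)$. Since $0<|a|\le M^{O(1)}$, this proves \eqref{eq:brieskorn}, and with it the case $q=0$.

Now $\phi(\ell_I)=\ell_I^2(1+2w)$ with $w$ of bounded size. The series $\sum_{r\ge1}(-1)^{r-1}(2^r/r)w^r$ is defined over $\Lambda$, has fewer than $2K$ nonzero terms, and has differential $\phi(\dd\ell_I/\ell_I)-2\,\dd\ell_I/\ell_I$. Therefore $(\phi-2^q)\lambda$ has a tame primitive when $q>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coeff}]
\noindent{\bf Step 1: A Koszul complex.}
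For $J\subseteq[k]$, possibly empty, let $\mathcal K_J^q$ consist of the $q$-forms with coefficients in
\[
\frac{\prod_{i\notin J}x_i^{d_i}}{g\,h^q}\,\Lambda[x].
\]
Logarithmic differentiation gives $\dd\mathcal K^q_J\subseteq\mathcal K^{q+1}_J$. Comparing orders in $t$ by means of \eqref{eq:hall}, we get
\begin{equation}\label{eq:kill}
\ct_T\mathcal K_J^q=0\qquad\text{if }T\cap J=\varnothing\text{ and }q\le k-1 .
\end{equation}
Let $\mathcal C^{r,q}$ be the module of alternating families $\omega_{j_1\dots j_r}\in\mathcal K^q_{\{j_1,\dots,j_r\}}$, and put
\[
(\partial\omega)_{j_0\dots j_r}=\sum_{s=0}^r(-1)^s\omega_{j_0\dots\widehat{j_s}\dots j_r}.
\]
For fixed $q$ this is the Koszul complex of the regular sequence $x_1^{d_1},\dots,x_k^{d_k}$ on a free $\Lambda[x]$-module. It is therefore exact at $r<k$.

Let $\epsilon\in\mathcal C^{k,0}$ be the constant family with $\epsilon_{1\dots k}=1$. The hypothesis on $g$ says that $\epsilon=\partial\omega^{k-1}$ for some $\omega^{k-1}\in\mathcal C^{k-1,0}$. Since $\dd\epsilon=0$, exactness gives successively
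\[
\omega^r\in\mathcal C^{r,k-1-r},\qquad \dd\omega^{r+1}=\partial\omega^r,\qquad r=k-2,\dots,0 .
\]
Replace all these forms by their homogeneous parts of degree zero. They are then tame, because their denominators divide $gh^{k-1}$. Moreover $\omega^0=0$, by \eqref{eq:kill} with $T=[k]$.

\medskip
\noindent{\bf Step 2: Cochains on a sphere.}
Consider chains $\tau=(T_1\subsetneq\dots\subsetneq T_r)$ of nonempty proper subsets of $[k]$, with $0\le r\le k-1$. They are the simplices of the barycentric subdivision of the boundary of a $(k-1)$-simplex. Put $\ct_\tau=\ct_{T_1}\cdots\ct_{T_r}$. On form-valued functions of chains define
\[
(\delta b)_\tau=\sum_{s=1}^r(-1)^s\ct_{T_s}b_{\tau\setminus T_s}.
\]
Then $\delta^2=0$, and $\delta$ commutes with $\dd$ and $\phi$. Let $j(T)=\min([k]\setminus T)$, and set
\[
b^r_\tau=\ct_\tau\omega^{r+1}_{k,j(T_1),\dots,j(T_r)}\quad(0\le r\le k-2),\qquad
z_\tau=\epsilon_{k,j(T_1),\dots,j(T_{k-1})}.
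\]
No $j(T_s)$ belongs to $T_1$, so \eqref{eq:kill} gives $\ct_\tau\omega^r_{j(T_1),\dots,j(T_r)}=0$ for $r\ge1$. The relations of Step~1 now become
\[
\dd b^0=0,\qquad \dd b^r=\delta b^{r-1}\quad(1\le r\le k-2),\qquad z=\delta b^{k-2}.
\]
The sequence $j(T_s)$ is nondecreasing. Thus $z_\tau\ne0$ requires $j(T_s)=s$ for all $s$, which means $T_s=[k]\setminus\{s,\dots,k-1\}$. So $z$ equals $\pm1$ on exactly one maximal simplex and vanishes on the others.

\medskip
\noindent{\bf Step 3: Passing to constants.}
For $0\le r\le k-2$ we construct a tame cochain $\tilde b^r$ and an integer polynomial $\Psi_r$ in $\phi$ such that
\[
\dd\tilde b^r=0,\qquad \delta\tilde b^r=\Psi_r\,\delta b^r .
\]
Start with $\tilde b^0=b^0$ and $\Psi_0=1$. For $r<k-2$, the values of $\tilde b^r$ are forms of degree $q=k-2-r>0$. Lemma~\ref{lem:derham} gives $\Theta=2^N(\phi-2^q)$ and a tame cochain $\eta$ with $\Theta\tilde b^r=\dd\eta$. Then $\Psi_{r+1}=\Theta\Psi_r$ and $\tilde b^{r+1}=\Psi_{r+1}b^{r+1}-\delta\eta$ have the required properties.

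At the last stage $\delta\tilde b^{k-2}=\Psi_{k-2}z$. On constants, $\Psi_{k-2}$ is multiplication by an odd number times $2^{O(\log M)}$. Also, $2^{O(\log M)}\tilde b^{k-2}$ has constant values, by Lemma~\ref{lem:derham}. On constant cochains $\delta$ is, up to sign, the reduced simplicial coboundary. Hence $2^Nz$ is an ordinary coboundary over $\Lambda$ for some $N=O(\log M)$. Evaluating on the fundamental cycle gives $2^N=0$ in $\Lambda$. Thus $K=O(\log M)$, which implies the theorem.
\end{proof}

\subsection{Euler classes in complex cobordism}

We use three standard facts; see~\cite{Rav}. The formal group law of $MU^*$ is universal. Its coefficients generate $MU^*$. If $v_j$ is the coefficient of $t^{2^j}$ in its doubling series $[2](t)$, then $v_0=2,v_1,v_2,\dots$ is a regular sequence.

Fix $d_i\ge1$, and let
\[
X_0=\prod_i\mathbb{CP}^{d_i-1},\qquad R=MU^*(X_0)=MU^*[x]/(x_1^{d_1},\dots,x_k^{d_k}).
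\]
Here $x_i$ is the Euler class of the $i$th Hopf bundle $L_i$. The Euler class $e_I$ of $\bigotimes_{i\in I}L_i$ is the formal sum of the $x_i$ with $i\in I$. Put $e_\varnothing=0$ and $s_i=[2](x_i)$. Let $H=\prod(e_I-e_J)$, where the product runs over ordered pairs of distinct, possibly empty, subsets of $[k]$.

\begin{lemma}\label{lem:kernel}
If $a\in R$ pulls back to zero on $\prod_i\mathbb{RP}^{2d_i-1}$, then $H^ca\in(s_1,\dots,s_k)$.
\end{lemma}

\begin{proof}
Write $\mathfrak s_j=(s_1,\dots,s_j)$. For $R$-submodules, write $\mathfrak a\preceq\mathfrak b$ if $H^c\mathfrak a\subseteq\mathfrak b$ for some $c=c(k)$. We first prove
\begin{equation}\label{eq:almost}
\{a\in R:s_ja\in\mathfrak s_{j-1}\}\preceq\mathfrak s_{j-1}.
\end{equation}
The argument follows Drinfeld's construction of level structures~\cite{Dri}. Since the $x_i$ are nilpotent, we may truncate $[2](t)$ to a polynomial of large degree. Divide it by $\Phi_j(t)=\prod_{J\subseteq[j-1]}(t-e_J)$:
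\[
[2](t)=\Phi_j(t)q_j(t)+\rho_j(t),\qquad\deg\rho_j<2^{j-1}.
\]
Put $r_j=q_j(x_j)$ and $\mathfrak r_j=(r_1,\dots,r_j)$. Modulo $(x_1,\dots,x_k)$ we have $r_j\equiv v_{j-1}$. The $x$-adic filtration of $R$ is finite, with free quotients over $MU^*$. Hence $r_1,\dots,r_k$ is a regular sequence in $R$.

For $J\subseteq[j-1]$ we have $\rho_j(e_J)=[2](e_J)\in\mathfrak s_{j-1}$. The Vandermonde determinant of these $2^{j-1}$ points divides $H$, so Cramer's rule gives
\[
H\bigl(s_j-\Phi_j(x_j)r_j\bigr)\in\mathfrak s_{j-1}.
\]
As $\Phi_j(x_j)$ divides $H$, induction yields $\mathfrak s_j\preceq\mathfrak r_j\preceq\mathfrak s_j$. If $s_ja\in\mathfrak s_{j-1}$, then $H^2r_ja\in\mathfrak s_{j-1}\preceq\mathfrak r_{j-1}$. Regularity lets us cancel $r_j$, and \eqref{eq:almost} follows.

Let $X_j\to X_{j-1}$ be the circle bundle of $L_j^{\otimes2}$, so that $X_k=\prod_i\mathbb{RP}^{2d_i-1}$. Let $\pi_j:R\to M_j=MU^*(X_j)$ be the pullback; it kills $\mathfrak s_j$. We show by induction that
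\[
M_j\preceq\pi_j(R),\qquad\ker\pi_j\preceq\mathfrak s_j ,
\]
using the Gysin sequence
\[
M_{j-1}\xrightarrow{s_j}M_{j-1}\to M_j\to M_{j-1}\xrightarrow{s_j}M_{j-1}.
\]
Suppose that $y\in M_{j-1}$ and $s_jy=0$. Write $H^cy=\pi_{j-1}(a)$. Then $s_ja\in\ker\pi_{j-1}\preceq\mathfrak s_{j-1}$, so by \eqref{eq:almost} a bounded power of $H$ kills $y$. This gives $M_j\preceq\pi_j(R)$.

If $\pi_j(a)=0$, then $\pi_{j-1}(a)=s_jy$ for some $y$. Writing $H^cy=\pi_{j-1}(a')$, we get $H^ca-s_ja'\in\ker\pi_{j-1}\preceq\mathfrak s_{j-1}$. This gives $\ker\pi_j\preceq\mathfrak s_j$.
\end{proof}

\begin{prop}\label{prop:transfer}
Suppose that some $A_k$-equivariant map $\prod_iS^{2d_i-1}\to\bigoplus_I\R_I^{\oplus2m_I}$ has no zero. Then, for every $K\ge1$,
\[
h^{cK}\prod_I\ell_I^{m_I}\in(2^K,x_1^{d_1},\dots,x_k^{d_k})\quad\text{in }\Z[x].
\]
\end{prop}

\begin{proof}
The map is a nowhere zero section of a complex bundle over $\prod_i\mathbb{RP}^{2d_i-1}$ whose Euler class is the pullback of $\prod_Ie_I^{m_I}$. Let $\widehat R$ be the graded ring of homogeneous power series in $x$ over $MU^*$. By Lemma~\ref{lem:kernel},
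\begin{equation}\label{eq:mu}
H^c\prod_Ie_I^{m_I}\in(x_1^{d_1},\dots,x_k^{d_k},s_1,\dots,s_k)\quad\text{in }\widehat R .
\end{equation}
We specialize this relation to a formal group in which every $x_i$ is a $2$-torsion point.

\medskip
\noindent{\bf Step 1: A polynomial logarithm.}
Over $\Z[\lambda_1,\dots,\lambda_k]$ put
\[
L(t)=t+\sum_{j=1}^k\lambda_jt^{2^j},\qquad F(s,t)=L^{-1}(L(s)+L(t))=s+t+z .
\]
This formal group law is classified by a homomorphism $\theta:MU^*\to\Z[\lambda]$. It is graded if $\lambda_j$ has degree $-2(2^j-1)$. The series $z$ satisfies
\[
z=-\sum_j\lambda_j\bigl(z^{2^j}+2G_j(s,t,z)\bigr),
\]
where $G_j$ is a homogeneous integer polynomial of degree $2^j$. Consider the series in $s,t$ whose coefficients of total degree $a$ are divisible by $2^{\lceil a/2^k\rceil}$, for every $a$. They form a closed subalgebra containing twice every monomial of degree at most $2^k$. Solving the equation by iteration from $0$ shows that $z$ lies in this subalgebra. Consequently
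\begin{equation}\label{eq:div}
\theta(MU^{-2a})\subseteq2^{\lceil a/2^k\rceil}\Z[\lambda],
\end{equation}
and these polynomials have ordinary degree at most $a$ in $\lambda$.

\medskip
\noindent{\bf Step 2: Specialization.}
In $\cO=\Lambda[x][1/h]$ put $v=2h^{-(2^{k+1}+1)}$ and $\mathcal D=\Lambda[x][v]$. Since $v^K=0$, the elements of $1+v\mathcal D$ are units of $\mathcal D$, and $h^{cK}\mathcal D\subseteq\Lambda[x]$.

The linear system $L(x_1)=\dots=L(x_k)=0$ in the unknowns $\lambda_j$ has determinant $\det(x_i^{2^j})$. By Moore's identity this is congruent to $h^2$ modulo $2$, so it is $h^2$ times a unit of $\mathcal D$. Thus the system has a solution with $\lambda_j\in h^{-2}\mathcal D$. Substitute this solution in $\theta$. By \eqref{eq:div},
\[
\theta(MU^{-2a})\subseteq(hv)^{\lceil a/2^k\rceil}\mathcal D .
\]
In particular $\theta$ vanishes for large $a$. It therefore extends to a homomorphism $\widehat R\to\mathcal D$ that fixes the $x_i$.

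The doubling series becomes a polynomial $p(t)\in2\cO[t]$ with $L(p(t))=2L(t)$. So $y=\theta(s_i)=p(x_i)$ is nilpotent and $L(y)=0$. Since $L(y)$ is $y$ times a unit, $\theta(s_i)=0$.

Finally, $\theta(e_I)\equiv\ell_I$ and $2\equiv0$ modulo $hv\mathcal D$. Hence $\theta(e_I-e_J)$ is $\ell_{I\triangle J}$ times a unit of $\mathcal D$, and $\theta(H)$ is $h^{2^k}$ times a unit. Applying $\theta$ to \eqref{eq:mu} gives $h^c\prod_I\ell_I^{m_I}\in(x_1^{d_1},\dots,x_k^{d_k})\mathcal D$. Multiplication by $h^{cK}$ clears the denominators.
\end{proof}

\subsection{Existence of zeros}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Suppose that some map has no zero. Put $d_i=\lceil n_i/2\rceil$, restrict the map to $\prod_iS^{2d_i-1}$, and enlarge each $m_I$ to $2\lceil m_I/2\rceil$. By Proposition~\ref{prop:transfer},
\[
g=h^{cK}\prod_I\ell_I^{\lceil m_I/2\rceil}\in(2^K,x_1^{d_1},\dots,x_k^{d_k})
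\]
for every $K\ge1$. Take $K=\lceil C_1\log(2+\dim U)\rceil$. Since $\deg g=O(\dim U+K)$, the conclusion of Theorem~\ref{thm:coeff} fails when $C_1$ is large. But if $C$ is large compared with $C_1$, the exponents of $g$ satisfy \eqref{eq:hall}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:stiefel}]
Extend the map equivariantly to $(S^{d-1})^k$, by Tietze's theorem and averaging. Append the inner products $\langle u_i,u_j\rangle$, $i<j$. The new map has the same zeros. Its target $U'=U\oplus W_2^+$ satisfies $\dim U'\le k(d-1)-C\log d$.

Let $m_I$ be the multiplicities in $U'$, and let $|T|=t$. Since $\binom tj\le\frac tk\binom kj$ for $j\ge1$,
\[
\sum_{I\subseteq T}m_I\le\frac tk\dim U'\le t(d-1)-\frac Ck\log d .
\]
For large $C$, Theorem~\ref{thm:spheres} applies.
\end{proof}

\section{Equipartition of measures: realizing test maps}

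\subsection{The test map}

For $u\in V_{d,k}$ and $\tau\in\R^k$ put
\[
g_{\mu,I}(u,\tau)=\int\prod_{i\in I}\sgn(\langle u_i,x\rangle-\tau_i)\,d\mu(x).
\]
By Walsh inversion, any $n$ of the hyperplanes $\langle u_i,x\rangle=\tau_i$ equipartition $\mu$ if and only if $g_{\mu,I}(u,\tau)=0$ for $1\le|I|\le n$.

Given $m$ measures with smooth positive densities, choose each $\tau_i$ to bisect the first measure. The remaining functions $g_{\mu,I}$ then form a $B_k$-equivariant map $V_{d,k}\to U_m$. General measures are handled by Gaussian convolution and compactness. This is \cite[proof of Theorem~1.3, Steps~2--3]{Mus}, which establishes the following.

\begin{lemma}\label{lem:test}
If every $B_k$-equivariant map $V_{d,k}\to U_m$ has a zero, then $\Delta^*(m,k,n)\le d$.
\end{lemma}

The rest of this section proves a converse.

\begin{prop}\label{prop:realize}
There is $\varepsilon_k>0$ with the following property. Let $m\ge C$ and $k\le d\le(\alpha/k+\varepsilon_k)m$, and suppose that some $B_k$-equivariant map $V_{d,k}\to U_m$ has no zero. Then there are $m$ measures in $\R^d$ with no orthogonal partition of the required kind.
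\end{prop}

As in Sober\'on's counterexample~\cite{Sob}, the measures will be small perturbations of a Gaussian. We choose them one at a time, by the method of removal of singularities of Gromov and Eliashberg~\cite{GE}.

\subsection{Approximation on separated sets}

For an integrable function $\rho$ on $\R^d$, define $g_{\rho,I}$ using the signed measure $\rho\,dx$, and put
\[
F_\rho(u)=\bigl(g_{\rho,I}(u,0)\bigr)_{1\le|I|\le n}.
\]
This is an equivariant map $V_{d,k}\to W$. It is smooth when $\rho\in C_c^\infty$, because rotating $u$ amounts to rotating $\rho$. Call a compact $B_k$-invariant set $Y\subseteq V_{d,k}$ \emph{separated} if frames from different orbits in $Y$ span subspaces that meet only in $0$.

\begin{lemma}\label{lem:dense}
If $Y$ is separated, then every $B_k$-equivariant map $f:Y\to W$ is a uniform limit of maps $F_\rho|_Y$ with $\rho\in C_c^\infty(\R^d)$.
\end{lemma}

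\begin{proof}
We may use complex Schwartz functions $\rho$, since we can afterwards take real parts and approximate in $L^1$. Fix $j\le n$. It is enough to find $\rho$ such that, on $Y$, the components of $F_\rho$ with $|I|<j$ vanish and those with $|I|=j$ approximate $f_I$. The errors can then be corrected in the order $j=1,\dots,n$.

Let $\psi(\xi)=\int\rho(x)e^{\mathrm i\langle x,\xi\rangle}dx$. The truncated integrals of $e^{\mathrm ist}/(\pi\mathrm it)$ over $t$ converge boundedly to $\sgn s$. Hence
\begin{equation}\label{eq:fourier}
g_{\rho,I}(u,0)=(\pi\mathrm i)^{-|I|}\,\mathrm{p.v.}\!\int_{\R^I}\psi\Bigl(\sum_{i\in I}t_iu_i\Bigr)\prod_{i\in I}\frac{dt_i}{t_i}.
\end{equation}
Let $\Sigma_j$ be the closed set of all vectors $\sum_{i\in I}t_iu_i$ with $u\in Y$ and $|I|=j$, and let $\Sigma_0=\{0\}$. Choose an odd continuous function $\chi$, supported in $1\le|t|\le2$, with $\int\chi(t)\,dt/t=1$. On $\Sigma_j$ define
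\[
\psi_0\Bigl(\sum_{i\in I}t_iu_i\Bigr)=(\pi\mathrm i)^jf_I(u)\prod_{i\in I}\chi(t_i).
\]
This is well defined because $Y$ is separated, $f$ is equivariant and $\chi$ is odd. It is continuous because the parametrization of $\Sigma_j$ is proper. Its support is compact and misses $\Sigma_{j-1}$.

By Tietze's theorem and smoothing, $\psi_0$ is a uniform limit on $\Sigma_j$ of smooth functions $\psi$ supported in a fixed compact set disjoint from $\Sigma_{j-1}$. For these $\psi$, the integral \eqref{eq:fourier} vanishes when $|I|<j$. When $|I|=j$, it extends over a fixed compact set on which all $t_i\ne0$, and so it tends to $f_I(u)$ uniformly.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $m$ and $d$ be as in Proposition~\ref{prop:realize}, and let $f_1,\dots,f_{m-1}:V_{d,k}\to W$ be smooth and $B_k$-equivariant. After adding to each $f_p$ an arbitrarily small map $F_{\rho_p}$ with $\rho_p\in C_c^\infty$, the set $Y=\{f_1=\dots=f_{m-1}\}$ is separated.
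\end{lemma}

\begin{proof}
Consider the pairs $(u,u')$ in different orbits whose spans meet nontrivially. Sort them by which vectors they share up to sign, and let $t\le k-1$ be the number of shared vectors. Each class is semialgebraic, of dimension at most $(2k-\max(t,1))d+k^2$.

For such a pair, consider the products $\prod_{i\in I}\sgn\langle u_i,x\rangle$ and $\prod_{i\in J}\sgn\langle u'_i,x\rangle$ with $1\le|I|,|J|\le n$. Omit those $J$ that involve only shared vectors. The remaining $2\alpha-\alpha_n(t)$ functions are linearly independent on the unit ball. Indeed, if $u'_i$ is not shared, a combination of products of the first kind does not jump across $(u'_i)^\perp$. So in any linear relation all coefficients with $i\in J$ vanish. This removes all products of the second kind, and those of the first kind are independent.

Thus $(u,u')\in Y\times Y$ imposes at least $(m-2)(2\alpha-\alpha_n(t))$ independent affine conditions on $(\rho_p)$. Since $n\ge2$, we have $\alpha_n(t)<\max(t,1)\,\alpha/k$ for $0\le t<k$. So for small $\varepsilon_k$ and large $m$, the number of conditions exceeds the dimension of the class.

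Let the $\rho_p$ range over the Fr\'echet space of smooth functions supported in the closed unit ball. Cover the classes by countably many compact pieces of smooth strata. The parameters for which $Y\times Y$ misses a given piece form an open set. This set is dense, by Sard's theorem applied to a finite-dimensional family for which the conditions are independent on the whole piece. Baire's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
The representation $U_m$ is the quotient of $W^{\oplus m}$ by the diagonal copy of $W_1^+$. So the hypothesis provides equivariant maps $f_1,\dots,f_m:V_{d,k}\to W$ such that
\begin{equation}\label{eq:free}
\text{no frame $u$ satisfies}\quad f_1(u)=\dots=f_m(u)\in W_1^+ .
\end{equation}
This condition is open in the uniform topology, so we may assume that the maps are smooth.

For $l=1,\dots,m$ in turn, do the following. Perturb the maps $f_p$ with $p\ne l$ by Lemma~\ref{lem:generic}, keeping \eqref{eq:free}, so that the set $Y$ where they all agree is separated. Maps of the form $F_\rho$ keep this form. Then replace $f_l$ by a map $F_\rho$ that is close to it on $Y$, using Lemma~\ref{lem:dense}. A frame violating \eqref{eq:free} must lie in $Y$, so a close enough approximation preserves \eqref{eq:free}. At the end, $f_l=F_{\rho_l}$ with $\rho_l\in C_c^\infty$ for every $l$.

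Let $\gamma$ be the standard Gaussian density. For small $\varepsilon>0$, the functions $\gamma+\varepsilon\rho_l$ are positive densities of measures $\mu_l$, and
\[
g_{\mu_l,I}(u,\tau)=\prod_{i\in I}\kappa(\tau_i)+\varepsilon\,g_{\rho_l,I}(u,\tau),\qquad
\kappa(s)=\int\sgn(x_1-s)\gamma(x)\,dx .
\]
Suppose that partitions $(u,\tau)$ exist along a sequence $\varepsilon\to0$. The equations with $|I|=1$ show that $g_{\rho_l,\{i\}}(u,\tau)$ does not depend on $l$. They also give $\kappa(\tau_i)=O(\varepsilon)$, with a constant depending on the $\rho_l$, and so $\tau\to0$. The other equations then give $g_{\rho_l,I}(u,\tau)\to0$ for $|I|\ge2$. A limit point of the frames $u$ violates \eqref{eq:free}.
\end{proof}

\section{Proof of the theorem on orthogonal partitions}

\subsection{Upper bound}

We have $\dim U_m=\alpha m-k$ and $\dim V_{d,k}=kd-\binom{k+1}2$. By Theorem~\ref{thm:stiefel}, the least $d_0\ge k$ for which every $B_k$-equivariant map $V_{d_0,k}\to U_m$ has a zero satisfies
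\[
d_0\le\alpha m/k+C\log m .
\]
Lemma~\ref{lem:test} gives $\Delta^*(m,k,n)\le d_0$. This is the upper bound of Theorem~\ref{thm:mass}. For large $m$, Proposition~\ref{prop:realize} applies to every $d$ with $k\le d<d_0$. Hence $\Delta^*(m,k,n)=d_0$, which proves Theorem~\ref{thm:equiv}.

\subsection{Lower bound: the divisibility lemma}

Put $P=\prod_{|I|\le n}\ell_I\in\Z[x]$ and $b=k+2$. Then $\deg P=\alpha\le2^{b-2}$.

\begin{lemma}\label{lem:hole}
Let $s\ge0$ and $N\ge1$, and suppose that $\iota(m_0)>s+(b+1)N$. Then
\[
P^{m_0}\in(2^N,x_1^D,\dots,x_k^D),\qquad D=\lceil(\alpha m_0+2^s)/k\rceil .
\]
\end{lemma}

\begin{proof}
Suppose that $x^a$ occurs in $P^{2^\sigma}$ with a coefficient of $2$-adic valuation $j$, and put $\delta=a_1-a_2$. Clearly $|\delta|\le\alpha2^\sigma$. The partial derivatives of $P^{2^\sigma}$ are divisible by $2^\sigma$, so $\delta\in2^{\sigma-j}\Z$.

If $j=0$, then $\delta\ne0$. Indeed, $P^{2^\sigma}\equiv P(x^{2^\sigma})\pmod2$, and $P$ is $x_1+x_2$ times a polynomial symmetric in $x_1,x_2$. Hence its monomials with $a_1=a_2$ have even coefficients.

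Expand $P^{m_0}=\prod_\sigma P^{2^\sigma}$, where $\sigma$ runs over the positions of the digits $1$ of $m_0$. Consider a term not divisible by $2^N$, with data $(j_\sigma,\delta_\sigma)$. Then $\sum j_\sigma<N$. The intervals $(\sigma-j_\sigma-b,\sigma]$ with $j_\sigma>0$ contain at most $(b+1)(N-1)$ integers in total. So some isolated digit, in a position $p>s$, lies in none of them.

For this digit $j_p=0$, and so $2^p\le|\delta_p|\le2^{p+b-2}$. For $\sigma>p$ we have $\sigma-j_\sigma\ge p+b$, so $2^{p+b}$ divides $\delta_\sigma$. The positions $\sigma<p$ contribute at most $\alpha2^{p-b+1}\le2^{p-1}$ in absolute value. Therefore $|\sum\delta_\sigma|\ge2^{p-1}\ge2^s$. The term thus has degree $\alpha m_0$ and two exponents that differ by at least $2^s$, so its largest exponent is at least $D$.
\end{proof}

We also need a stability property of $\iota$. Deleting the last $t$ digits of a number lowers $\iota$ by at most $t$. Subtracting an integer in $[0,2^s)$ lowers it by at most $s+b+1$, because a borrow destroys at most one isolated digit in the positions $\ge s+b$.

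\subsection{Lower bound: maps without zeros}

\begin{prop}\label{prop:nozero}
There is $C_1=C_1(k)$ with the following property. If $e\ge1$ is an integer, $\iota(m)\ge C_1e$ and $k\le d\le(\alpha m+e)/k$, then some $B_k$-equivariant map $V_{d,k}\to W^{\oplus m}$ has no zero.
\end{prop}

We use two known theorems. First, a real vector bundle of rank $r$ over a finite complex of dimension less than $2(r-1)$ has a nowhere zero section if its stable cohomotopy Euler class vanishes \cite[Part~II, \S4]{CJ}. Second, a mod~$2$ cohomology class of a finite group is nilpotent if it vanishes on all elementary abelian $2$-subgroups~\cite{Qui}. The passage from this second theorem to other cohomology theories is in the spirit of~\cite{MNN}.

\begin{proof}
Let $E$ be the Postnikov truncation $\tau_{\le e}\mathbb S$ of the sphere spectrum. It is a commutative ring spectrum with $\pi_0E=\Z$.

\medskip
\noindent{\bf Step 1: Orientations.}
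Let $G$ be a finite group. The obstruction groups $H^i(BG;\pi_iBO)$, $i\ge1$, are killed by $|G|$. So the sum of $|G|^{e+1}$ copies of any representation lifts stably to the $(e+1)$-connected cover of $BO$. The Thom spectrum of that cover is obtained from $\mathbb S$ by attaching cells of dimension at least $e+2$. Hence such a sum is $E$-orientable.

Write $r=|B_k|^{e+1}=2^tq$ with $q$ odd, so that $t\ge e+1$. Choose Euler classes
\[
w\in E^{r\alpha}(BB_k)\ \text{ of }W^{\oplus r},\qquad
y_i\in E^{2^t}(BA_k)\ \text{ of }\R_{\{i\}}^{\oplus2^t}.
\]
In $H^*(BA_k;\mathbb F_2)=\mathbb F_2[a_1,\dots,a_k]$, they reduce to $P(a)^r$ and $a_i^{2^t}$. The Postnikov filtration of $E$ shows that $2^N$ kills $E^i(BA_k)$ for all $i>0$, where $N=k(e+1)$.

\medskip
\noindent{\bf Step 2: Nilpotence.}
Let $G$ be $A_k$ or $B_k$, and let $\xi\in E^*(BG)$ have positive even degree. Suppose that its integral image $\xi_\Z$ is killed by $2^k$, and that its mod~$2$ image vanishes on all elementary abelian $2$-subgroups. We claim that $\xi^\nu=0$ for some $\nu=O(e)$ independent of $\xi$.

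The ring $H^*(BG;\mathbb F_2)$ is noetherian. So Quillen's theorem gives $c=c(k)$ such that $\xi_\Z^c$ is divisible by $2$. Then $\xi_\Z^{ck+1}=0$, and $\xi^{ck+1}$ lifts to the cover $\tau_{\ge1}E$. A product of $e+1$ such classes is zero, because $(\tau_{\ge1}E)^{\wedge(e+1)}$ is $e$-connected. This proves the claim.

In particular, writing $\res$ for restriction to $A_k$,
\begin{equation}\label{eq:nil}
\bigl(\res w-P(y)^q\bigr)^\nu=0 .
\end{equation}

\medskip
\noindent{\bf Step 3: Reduction to $A_k$.}
Let $Q=\prod_{i<j}(x_i+x_j)$, which divides $P$. Put
\[
z=y_1^{k-1}y_2^{k-2}\cdots y_{k-1}\cdot(P^q/Q)(y),
\]
and let $\tr$ be the transfer from $A_k$ to $B_k$. We check that Step~2 applies to $w-\tr z$. Both integral images are killed by $2^k$. For $w$, this holds because $W$ has a nonzero vector fixed by the subgroup $S_k$ of index $2^k$.

Modulo $2$, the class $\res\tr z$ is the sum of the $S_k$-translates of $z$. By the Vandermonde identity it equals $P(a)^r$, as does $\res w$. Now let $V\not\subseteq A_k$ be an elementary abelian $2$-subgroup. By the double coset formula, $\tr z$ restricts on $V$ to a sum of transfers from the proper subgroup $V\cap A_k$. These vanish modulo $2$.

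The class $w$ also vanishes on $V$, by the argument of \cite[Lemma~2.1]{Mus}. Indeed, $V$ is orthogonally diagonalizable, so it fixes a subspace of dimension at least $k$ in the space of symmetric $k\times k$ matrices. Its fixed subspace among the diagonal matrices has dimension less than $k$. So $V$ fixes a nonzero vector in the off-diagonal summand $W_2^+$.

Hence $(w-\tr z)^\nu=0$. The image of the transfer is an ideal, so $w^\nu=\tr z'$ for some $z'\in E^*(BA_k)$.

\medskip
\noindent{\bf Step 4: Vanishing.}
Put $p=\lfloor m/r\rfloor$ and $m_0=q(p-2\nu)$, so that
\[
0\le m/2^t-m_0\le q(2\nu+1).
\]
Let $s$ be the least integer with $2^s\ge\alpha q(2\nu+1)+e$. The numbers $t,s,N$ are all $O(e)$. For large $C_1$, the stability property of $\iota$ gives $m_0>0$ and $\iota(m_0)>s+(b+1)N$. So Lemma~\ref{lem:hole} applies, and its number $D$ satisfies
\[
2^tD\ge(\alpha m+e)/k\ge d .
\]
Thus $u\mapsto u_i$ gives a nowhere zero section of $\R_{\{i\}}^{\oplus2^tD}$ over $V_{d,k}/A_k$, and $y_i^D=0$ on this space. By Lemma~\ref{lem:hole} and Step~1, $P(y)^{m_0}=0$ there as well. By \eqref{eq:nil}, the class $\res w^{p-\nu}$ is divisible by $P(y)^{m_0}$. Therefore
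\[
w^p=\tr\bigl(z'\cdot\res w^{p-\nu}\bigr)=0\quad\text{on }X=V_{d,k}/B_k .
\]

Let $\zeta$ be the bundle over $X$ associated with $W^{\oplus m}$. Its stable cohomotopy Euler class is a map from the Thom spectrum $X^{-\zeta}$ to $\mathbb S$. Since $pr\le m$, the bundle $\zeta$ has a summand with $E$-Euler class $w^p=0$. By multiplicativity, the composite $X^{-\zeta}\to\mathbb S\to E$ is null. The cells of $X^{-\zeta}$ have dimension at most $kd-\alpha m\le e$, so the map to $\mathbb S$ is itself null. Finally, $\dim X\le\alpha m+e<2(\alpha m-1)$ when $C_1$ is large. Hence $\zeta$ has a nowhere zero section.
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:stiefel}]
Take large $m$ with $\iota(m)\ge c\log m$. Put $e=\lfloor\iota(m)/C_1\rfloor$ and $d=\lfloor(\alpha m+e)/k\rfloor$. Proposition~\ref{prop:nozero} gives a $B_k$-equivariant map $V_{d,k}\to W^{\oplus m}$ without zeros, although
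\[
\dim V_{d,k}-\dim W^{\oplus m}\ge e-O(1)\ge c\log d .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:mass}]
Two hyperplanes that cut the standard Gaussian into four equal parts are orthogonal. Adding this measure to a family therefore shows that
\[
\Delta(m,k,n)\ge\Delta^*(m-1,k,n).
\]
After increasing $C$, we may assume that $m$ is large. Put $e=\lfloor\iota(m-2)/C_1\rfloor$. We claim that
\[
\Delta^*(m-1,k,n)\ge\frac{\alpha(m-2)+e}{k}.
\]
For $e=0$ this follows from \eqref{eq:oldlower}. For $e\ge1$ it follows from Proposition~\ref{prop:nozero} and Theorem~\ref{thm:equiv}, because $W^{\oplus(m-2)}\subseteq U_{m-1}$. Since $\iota(m-2)\ge\iota(m)-O(1)$, the proof is complete.
\end{proof}

\end{document}
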